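\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathbf e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\bG}{\mathbf G}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\bW}{\mathbf W}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
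\DeclareMathOperator{\re}{Re}
\def\SL{{\mathrm{SL}}}
\def\GL{{\mathrm{GL}}}
\def\Mp{{\mathrm{Mp}}}
\def\Spin{{\mathrm{Spin}}}
\def\PGSO{{\mathrm{PGSO}}}

\begin{document}

\title[Distinguished Forms and Triality]{Distinguished Automorphic Forms \\ and Arthur's Conjecture for Triality $\Spin(8)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F70, 11F27, 22E55}
\keywords{triality $\Spin(8)$, near equivalence class, Fourier coefficient, theta correspondence}

\maketitle

\section{\bf Introduction}

This paper determines the full near equivalence classes attached to a family of Arthur parameters of triality $\Spin_8$, and characterizes their members by Fourier coefficients. Let $F$ be a number field, $E/F$ a cubic field extension and $G=\Spin_8^E$ the corresponding quasi-split simply connected group of type $D_4$. The A-parameters $\psi$ in question are those whose restriction to $\SL_2(\C)$ has Jordan type $(3,3,1,1)$. Each of them determines a near equivalence class $\cA_{2,\psi}(G)$ in the discrete spectrum.
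\vskip 5pt

In \cite{GS}, Gan and Savin used exceptional theta lifting from the automorphism groups $H_C$ of twisted composition algebras to construct a global A-packet $\{\pi_\eta\}$ and a submodule $V[\psi]\subset\cA_{2,\psi}(G)$. Their main theorem \cite[Thm. 16.8]{GS} states that each $\pi_\eta$ has the discrete multiplicity predicted by Arthur. It does not exclude further members of $\cA_{2,\psi}(G)$, having a local component outside the local packet. It also rests on two archimedean statements whose proofs are deferred there. One is the irreducibility of theta lifts, since established over $\R$ in \cite{GLPS}. The other is the description of Fourier functionals in \cite[(16.7)]{GS}.
\vskip 5pt

We prove the following results over every number field, assuming neither of these statements.
\begin{itemize}
\item[(A)] Arthur's conjecture for these parameters, as formulated in \cite[\S 16.1]{GS}, holds in full:
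\[ \cA_{2,\psi}(G)=V[\psi]\cong\bigoplus_\eta \dim\Hom_{S_\psi}(\eta,\C)\cdot\pi_\eta . \]
In fact $V[\psi]$ contains every irreducible space of automorphic forms, square-integrable or not, which is nearly equivalent to its members (Theorems \ref{T:exhaust} and \ref{T:AMF}).
\vskip 3pt
\item[(B)] An irreducible space of automorphic forms lies in some $V[\psi]$ if and only if its nondegenerate Fourier coefficients along the Heisenberg parabolic are supported on a finite nonzero number of orbits. The distinguished ones, for which there is a single orbit, are exactly the theta lifts from the groups $H_C$ (Theorem \ref{T:main} and Corollary \ref{C:dist}).
\vskip 3pt
\item[(C)] If the local components of such a space are local theta lifts at a set of places of positive upper density, however small, then it lies in some $V[\psi]$. Suitable sets of density zero also suffice (Theorem \ref{T:main}).
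\end{itemize}
\vskip 5pt

The central ingredient is a local-global principle (Theorem \ref{T:LG}). It says that any abstract functional on an automorphic module, equivariant for a nondegenerate character of the Heisenberg group, is controlled by the automorphic Fourier coefficients. It requires no information at the ramified or archimedean places, and therefore it can be used to obtain such information. For (B) and (C) we need a second ingredient, a classification of the unramified representations which support no cube of ramified discriminant (Theorem \ref{T:local}).
\vskip 5pt

The paper is laid out as follows.
\begin{itemize}
\item[-] In \S\ref{S:structure} we fix notation, and in \S\ref{S:recall} we state the results of \cite{GS} that we use.
\item[-] The local-global principle is proved in \S\ref{S:LG}. In \S\ref{S:theta} it is applied to the minimal representation of $E_6$.
\item[-] In \S\ref{S:NE} we prove (A), together with the archimedean statements it needs.
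\item[-] The purely local \S\ref{S:local} treats unramified representations, and (B) and (C) follow in \S\ref{S:main}.
\end{itemize}
\vskip 5pt

Several earlier works are related to our results or have supplied ideas for the proofs.
\begin{itemize}
\item For $G_2$, analogs of (A) were proved for some cubic unipotent packets in \cite{G}, for short root packets in \cite{GG}, and for certain dihedral long root packets in \cite{BHLS}. The last two rely on Rankin--Selberg integrals, which we do not use.
\item The models for (B) are the theorems of Gelbart and Piatetski-Shapiro \cite{GPS} and of J.-S. Li \cite{Li} that distinguished forms on metaplectic and symplectic groups are theta series.
\item The proof of Theorem \ref{T:LG} combines three known devices: cutting off in a Kirillov model and appealing to weak approximation, as in the proof of strong multiplicity one in \cite{PS}; convolution by Schwartz functions on unipotent groups, as in \cite{H,KS}; and the recovery of a form from its constant term along the highest root group, as in \cite{GGS}.
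\item In \S\ref{S:local} we use a Fourier--Jacobi module of the kind studied in \cite{We,JLS} and an exchange of roots as in \cite{GoGS}.
\end{itemize}

\vskip 10pt
\section{\bf Structure Theory and Twisted Cubes}\label{S:structure}

We refer to \cite[\S 2, \S 5]{GS} and \cite{GS2} for the structure theory recalled here.

\subsection{\bf Root subgroups.}
The group $G$ contains a split group $G_2$, whose maximal torus gives a root system of type $G_2$ in $G$. Let $\alpha$ and $\beta$ be the short and long simple roots, and $\beta_0=3\alpha+2\beta$ the highest root. The root subgroup $U_\gamma=\{x_\gamma(z)\}$ is parametrized by $E$ if $\gamma$ is short and by $F$ if $\gamma$ is long. The Heisenberg parabolic $P=MN$ has
\[ M\cong\GL_2(E)^{\det},\qquad N=U_\beta U_{\alpha+\beta}U_{2\alpha+\beta}U_{3\alpha+\beta}Z,\qquad Z=U_{\beta_0}=[N,N]. \]
We also set
\[ Z'=U_{3\alpha+\beta}Z,\qquad G_\beta=\langle U_\beta,U_{-\beta}\rangle\cong\SL_2 . \]
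The group $G_\beta$ acts on the vector group $Z'$ by its standard representation.

\subsection{\bf Cubes.}\label{SS:cubes}
The linear dual $W$ of $N/Z$ is the space of $E$-twisted cubes. We write a cube as $\Sigma=(a,u,u',b)\in F\oplus E\oplus E\oplus F$, the entries being dual to $U_{3\alpha+\beta}$, $U_{2\alpha+\beta}$, $U_{\alpha+\beta}$, $U_\beta$ in this order. The central element $\beta_0^\vee(t)$ of $M$ acts on $W$ as the scalar $t^{-1}$. The discriminant $\Delta$ is a quartic form on $W$ which transforms under $M$ by the square of a character, and
\begin{equation}\label{E:disc}
\Delta(0,u,0,b)=\pm4b\,N_{E/F}(u).
\end{equation}
A cube is \emph{nondegenerate} if $\Delta(\Sigma)\ne0$. Such cubes form one geometric orbit. Their rational orbits, over $F$ or a completion $F_v$, correspond bijectively to the isomorphism classes of $E$-twisted composition algebras of rank $2$, by a map $\Sigma\mapsto C_\Sigma$. All twisted composition algebras below have rank $2$. The quadratic invariant $K_C$ of $C=C_\Sigma$ is given by the square class of $\Delta(\Sigma)$. The stabilizer $H_\Sigma\subset M$ is isomorphic to $H_C=\Aut_E(C)$. It has two components, and $H^0_\Sigma$ is a torus which is anisotropic over $F$.

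\begin{lemma}\label{L:lang}
For almost all $v$, two cubes in $W(\cO_v)$ whose discriminants are units in the same square class are conjugate under $M(\cO_v)$.
\end{lemma}

\begin{proof}
The group $M$ acts on the variety $\{(\Sigma,d):d^2=\Delta(\Sigma)\neq0\}$, a double cover of the open orbit. This variety is geometrically connected, because $\Delta$ is not a square by (\ref{E:disc}). It is thus homogeneous, with connected stabilizers $H_\Sigma^0$. Hence for almost all $v$, the transporter of any two of its $\cO_v$-points is a torsor under a smooth group scheme with connected fibers. It has an $\cO_v$-point by Lang's theorem and Hensel's lemma.
\end{proof}

The \emph{genus} of a nondegenerate $\Sigma\in W(F)$ is the set of rational cubes which are $M(F_v)$-conjugate to $\Sigma$ for every $v$. By the lemma, it equals $W(F)\cap M(\A)\Sigma$. It is a finite union of $M(F)$-orbits \cite[Lemma 15.5]{GS}.

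\subsection{\bf Automorphic forms.}
Let $\cA(G)$ be the space of automorphic forms and $\cA_2(G)$ the subspace of square-integrable ones. By an \emph{automorphic representation} we mean an irreducible submodule of $\cA(G)$. A submodule of finite length will be identified with its Casselman--Wallach completion. This is a representation of $G(\A)$ of moderate growth which embeds continuously in $C^\infty(G(F)\backslash G(\A))$; see \cite[Chap. 11]{Wa}. An infinite sum of automorphic representations means the algebraic sum of their completions. All linear functionals are continuous.
\vskip 5pt

Fix a nontrivial character $\e$ of $F\backslash\A$. A cube gives a character $\e_\Sigma(n)=\e(\langle\Sigma,n\rangle)$ of $N(F_v)$ or $N(\A)$, and a functional transforming by this character is called a \emph{$\Sigma$-functional}. At a finite place, $\pi_{N,\Sigma}$ denotes the corresponding twisted Jacquet module. For $\Sigma\in W(F)$, put
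\[ f_\Sigma(g)=\int_{N(F)\backslash N(\A)}f(ng)\,\overline{\e_\Sigma(n)}\,dn, \]
so that $f_{\gamma\Sigma}(g)=f_\Sigma(\gamma^{-1}g)$ for $\gamma\in M(F)$. We say that $\pi\subset\cA(G)$ \emph{supports} $\Sigma$ if $f_\Sigma\ne0$ for some $f\in\pi$. For nondegenerate $\Sigma$ we write
\[ \cF_\Sigma(f)=f_\Sigma|_{H_\Sigma(\A)} . \]
This is a smooth function on $H_\Sigma(F)\backslash H_\Sigma(\A)$, and the map $\cF_\Sigma$ is $H_\Sigma(\A)$-equivariant.

\vskip 10pt
\section{\bf Theta Lifts and A-parameters}\label{S:recall}

Everything in this section is taken from \cite{GS}, where the parabolic opposite to $P$ is used instead of $P$.

\subsection{\bf Dual pairs.}
A twisted composition algebra $C$ gives a Jordan algebra $J=E\oplus C$ and a dual pair $G\times H_C\to G_J$, where $G_J^0$ is adjoint of type $E_6$. The group $G_J$ has the same long root subgroups as $G$, and a Heisenberg parabolic $M_JN_J$ with $[N_J,N_J]=Z$. Let $W_J$ be the dual of $N_J/Z$ and $\Omega\subset W_J$ the orbit of highest weight vectors.

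For nondegenerate $\Sigma$, let $\Omega_\Sigma$ be the fiber over $\Sigma$ of the restriction map $\Omega\to W$. It is a torsor under each of the commuting groups $H_\Sigma$ and $H_C$, and it has a rational point if and only if $C_\Sigma\cong C$ \cite[Cor. 5.3, Prop. 12.3]{GS}. Such a point $\omega$ defines an isomorphism
\begin{equation}\label{E:iota}
\iota:H_\Sigma\longrightarrow H_C,\qquad t\,\iota(t)\,\omega=\omega,
\end{equation}
by which we identify the two groups.

We say that $C$ is \emph{of type $K$}, for an \'etale quadratic algebra $K$, if $[K][K_E][K_C]=1$, where $K_E$ is the discriminant algebra of $E$. Then $H_C^0$ is isomorphic, canonically up to inversion, to the torus
\[ T_K=\{x\in(E\otimes K)^\times:N_{E\otimes K/E}(x)\in F^\times\}/K^\times . \]

\subsection{\bf A-parameters.}\label{SS:param}
The centralizer in $\PGSO_8(\C)\rtimes S_3$ of an $\SL_2(\C)$ of Jordan type $(3,3,1,1)$ is $T_K^\vee\rtimes(S_2\times S_3)$. Thus an A-parameter $\psi$ with this $\SL_2(\C)$ amounts to a quadratic algebra $K$ and a unitary Hecke character $\chi$ of $T_K$, up to inversion \cite[\S 15.1]{GS}. We write $\psi=\psi(K,\chi)$, and $S_\psi$, $S_{\psi_v}$ for its component groups. For $\eta=\otimes_v\eta_v$ with $\eta_v\in\Irr(S_{\psi_v})$ almost always trivial, put
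\[ m_\eta=\dim\Hom_{S_\psi}(\eta,\C). \]

Let $v$ be a finite place unramified in $E$. An unramified quadratic $F_v$-algebra $K$ and an unramified quasi-character $\chi$ of $T_K(F_v)$ give an element $s$ of the above centralizer lying over Frobenius. Let $\pi(K,\chi)\cong\pi(K,\chi^{-1})$ be the $G(\cO_v)$-spherical irreducible representation whose Satake parameter is the product of $s$ with $\mathrm{diag}(q_v^{1/2},q_v^{-1/2})\in\SL_2(\C)$. An automorphic representation $\pi$ \emph{belongs to} $\psi(K,\chi)$ if $\pi_v\cong\pi(K_v,\chi_v)$ for almost all $v$. The sum of the square-integrable ones which belong to $\psi$ is $\cA_{2,\psi}(G)$.

\subsection{\bf Nonarchimedean results.}

\begin{thm}[Gan--Savin]\label{T:GSlocal}
Let $v$ be a finite place, $C$ a twisted composition algebra over $F_v$, $\Pi_C$ the minimal representation of $G_J(F_v)$, and $\Sigma\in W(F_v)$ nondegenerate.
\begin{itemize}
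\item[(i)] For $0\neq\omega\in W_J(F_v)$, the space of $\omega$-functionals on $\Pi_C$ has dimension $1$ if $\omega\in\Omega$, and is zero otherwise.
\item[(ii)] $(\Pi_C)_{N,\Sigma}\cong\mu_v\otimes C_c^\infty(\Omega_\Sigma(F_v))$, for a character $\mu_v$ of $H_\Sigma(F_v)/H^0_\Sigma(F_v)$.
\item[(iii)] For an irreducible unitary representation $\rho$ of $H_C(F_v)$, the maximal $\rho$-isotypic quotient of $\Pi_C$ is $\theta_C(\rho)\boxtimes\rho$ with $\theta_C(\rho)$ irreducible. The module $\theta_C(\rho)_{N,\Sigma}$ is $\mu_v\bar\rho$ if $C_\Sigma\cong C$, and is zero otherwise.
\item[(iv)] If $E_v$, $K$ and $\chi$ are unramified and $\chi$ is unitary, then $\pi(K,\chi)\cong\theta_{C'}(\rho)$ for some $C'$ of type $K$ and some $\rho$ whose restriction to $H_{C'}^0(F_v)$ contains $\chi$ or $\chi^{-1}$.
\end{itemize}
\end{thm}

See \cite[\S 8.2]{GS} for (i), \cite[Prop. 12.3]{GS} for (ii), \cite[Thm. 12.1, (12.6)]{GS} for (iii), and \cite[Cor. 10.7, Thm. 12.1, \S 16.2]{GS} for (iv). We call the representations $\theta_C(\rho)$ \emph{local theta lifts}.

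\subsection{\bf Global results.}
Let $C$ be defined over $F$ and of type $K$. Let $V_C[\chi]$ be the space of automorphic forms on $H_C$ all of whose right translates restrict on $H_C^0(\A)$ to elements of $\C\chi+\C\chi^{-1}$. It is a direct sum of irreducible admissible representations with local components of dimension at most $2$, and the spaces $V_C[\chi]$ span $\cA(H_C)$ \cite[\S 14.2]{GS}.

The global minimal representation $\Pi=\otimes_v\Pi_v$ has a $G_J(F)G_J^0(\A)$-equivariant embedding $\theta$ in $\cA(G_J^0)$. For $\rho\subset\cA(H_C)$, the theta lift $\Theta_C(\rho)$ is spanned by the forms
\[ \theta(\phi,\xi)(g)=\int_{H_C(F)\backslash H_C(\A)}\theta(h\phi)(g)\,\overline{\xi(h)}\,dh,\qquad \phi\in\Pi,\ \xi\in\rho . \]
Let $V[\psi]$ be the sum of the $\Theta_C(V_C[\chi])$ over all $C$ of type $K$.

\begin{thm}[Gan--Savin]\label{T:GSglobal}
Let $\psi=\psi(K,\chi)$.
\begin{itemize}
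\item[(i)] A Hecke character $\chi'$ of $T_K$ with $\chi'_v\in\{\chi_v,\chi_v^{-1}\}$ for almost all $v$ equals $\chi$ or $\chi^{-1}$.
\item[(ii)] $V[\psi]\subset\cA_{2,\psi}(G)$.
\item[(iii)] For irreducible $\rho\subset\cA(H_C)$, the lift $\Theta_C(\rho)$ supports a nondegenerate cube $\Sigma$ if and only if $C_\Sigma\cong C$. In this case, choose $\omega\in\Omega_\Sigma(F)$ and put $\ell(\phi)=\theta(\phi)_\omega(1)$. Then
\begin{equation}\label{E:FC}
\theta(\phi,\xi)_\Sigma(g)=\int_{H_C(\A)}\ell(gh\phi)\,\overline{\xi(h)}\,dh .
\end{equation}
\item[(iv)] For every place $v$ there is a natural bijection $j_v$ from $\Irr(S_{\psi_v})$ to the set of pairs $(C_v,\rho_v)$, where $C_v$ is of type $K_v$ and $\rho_v\in\Irr(H_{C_v}(F_v))$ lies over $\chi_v$ or $\chi_v^{-1}$. Let $C$ run over the algebras of type $K$, and $\rho$ over the irreducible summands of $V_C[\chi]$ counted with multiplicity. Then exactly $m_\eta$ of the pairs $(C,\rho)$ localize to $j_v(\eta_v)$ at every $v$.
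\end{itemize}
\end{thm}

See \cite[Prop. 14.1]{GS} for (i), \cite[Props. 14.2, 16.2]{GS} for (ii), \cite[Prop. 14.5]{GS} for (iii), and \cite[\S\S 16.4--16.10]{GS} for (iv). None of these involves the archimedean theorems of \cite[\S 13]{GS}; in particular (iv) concerns only the groups $H_C$. Note that $h\mapsto\ell(h\phi)$ is integrable on $H_C(\A)$. Indeed, (\ref{E:FC}) unfolds the integral over a compact space of a Fourier series which converges absolutely and uniformly.

\vskip 10pt
\section{\bf A Local-Global Principle}\label{S:LG}

We treat two situations together, letting
\[ (\bG,\bM,\bN,\bW,\cX)=(G,M,N,W,\{\Delta\ne0\})\quad\text{or}\quad(G_J^0,M_J^0,N_J,W_J,\Omega). \]
In both, $a(\Sigma)$ denotes the coordinate of $\Sigma\in\bW$ dual to $U_{3\alpha+\beta}$. Fix a submodule $\cV\subset\cA(\bG)$ of finite length and a finite nonempty set $S$ of places. Write $\A=F_S\times\A^S$.

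\subsection{\bf Gluing vectors.}
We call a compactly supported $\cV$-valued function on a free $F_S$-module \emph{smooth} if it is $C^\infty$ in the archimedean variables, uniformly locally constant in the others, and takes values fixed by one open subgroup of the finite adelic points of $\bG$.

\begin{lemma}\label{L:glue}
Let $\mathfrak a$ be an $F$-subspace of $\mathrm{Lie}(\bN)$, and let $\Phi:\mathfrak a^*(F_S)\to\cV$ be smooth and compactly supported. There is a vector $I(\Phi)\in\cV$ such that
\[ \cL(I(\Phi))=\cL(\Phi(\zeta)) \]
for every $\zeta\in\mathfrak a^*(F_S)$ and every functional $\cL$ on $\cV$ which satisfies $\cL\circ\exp(y)=\e(\langle\zeta,y\rangle)\cL$ for all $y\in\mathfrak a(F_S)$.
\end{lemma}

\begin{proof}
With dual Haar measures, put
\[ \widehat\Phi(y)=\int_{\mathfrak a^*(F_S)}\Phi(\zeta)\,\overline{\e(\langle\zeta,y\rangle)}\,d\zeta,\qquad I(\Phi)=\int_{\mathfrak a(F_S)}\exp(y)\cdot\widehat\Phi(y)\,dy . \]
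The function $\widehat\Phi$ has compact support in the nonarchimedean variables, and decreases rapidly in the archimedean ones for every seminorm. Since $\cV$ has moderate growth, the second integral converges in $\cV$. The stated identity is Fourier inversion for $\cL\circ\Phi$.
\end{proof}

\subsection{\bf Abstract and automorphic functionals.}

\begin{thm}\label{T:LG}
Assume that $\cV$ supports no element of $\bW(F)$ outside the Zariski closure $\overline\cX$. Let $\Sigma_0\in\cX(F_S)$ and $f\in\cV$. Suppose that
\begin{equation}\label{E:hyp}
f_\Sigma(mg)=0
\end{equation}
for all $g\in\bG(\A^S)$, $\Sigma\in\cX(F)$ and $m\in\bM(F_S)$ with $m\Sigma_0=\Sigma$. Then $\cL(f)=0$ for every $\cL\in\Hom_{\bN(F_S)}(\cV,\e_{\Sigma_0})$.
\end{thm}

The first assumption is empty when $\bG=G$.

\begin{proof}
The $\bM$-module $\bW$ is absolutely irreducible and $\bM$ contains the scalars. So there is $m_0\in\bM(F_S)$ with $a(m_0\Sigma_0)=1$. Replacing $(\Sigma_0,f,\cL)$ by $(m_0\Sigma_0,m_0f,\cL\circ m_0^{-1})$, we may assume $a(\Sigma_0)=1$. We shall modify $f$ twice, without changing $\cL(f)$, and arrive at $0$.
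\vskip 5pt

The set $\cX(F_S)$ is a submanifold of $\bW(F_S)$, open in $\overline\cX(F_S)$, and the orbit map $\bM(F_S)\to\cX(F_S)$ is a submersion. At each place of $S$, compose a local retraction onto this submanifold with a local section of the orbit map. This gives a neighborhood $\mathcal U$ of $\Sigma_0$ in $\bW(F_S)$ and an analytic map $\sigma:\mathcal U\to\bM(F_S)$ with
\[ \sigma(\Sigma_0)=1,\qquad \sigma(\Sigma)\Sigma_0=\Sigma\quad\text{for }\Sigma\in\mathcal U\cap\overline\cX(F_S). \]
Take $\kappa\in C_c^\infty(\mathcal U)$ with $\kappa(\Sigma_0)=1$. Apply Lemma \ref{L:glue} to a complement $\mathfrak a$ of $\mathrm{Lie}(Z)$ and the function $\Sigma\mapsto\kappa(\Sigma)\,\sigma(\Sigma)f$. We obtain $f'\in\cV$ with $\cL(f')=\cL(f)$. For $\Sigma\in\bW(F)$ and $g\in\bG(\A^S)$, the lemma also applies to the functional $\varphi\mapsto\varphi_\Sigma(g)$. Hence, by our assumptions,
\begin{equation}\label{E:step1}
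f'_\Sigma(g)=\kappa(\Sigma)\,f_\Sigma(\sigma(\Sigma)g)=0 .
\end{equation}
\vskip 5pt

Next we consider Fourier coefficients along $Z'$. They are indexed by the rational points $\zeta$ of the dual plane $Z'^*$, and we write them as $f'_\zeta$. The restriction $\zeta_0$ of $\Sigma_0$ to $Z'$ is rational, since it is trivial on $Z$ and $a(\Sigma_0)=1$. Its stabilizer in $G_\beta$ is $U_\beta\subset\bN$. Expanding along $\bN/Z$ and using (\ref{E:step1}), we get
\begin{equation}\label{E:step2}
f'_{\zeta_0}(ng)=\sum_{a(\Sigma)=1}\e_\Sigma(n)\,f'_\Sigma(g)=0\qquad\text{for }n\in\bN(\A),\ g\in\bG(\A^S).
\end{equation}
Choose a neighborhood $\mathcal U'$ of $\zeta_0$ in $Z'^*(F_S)$ and an analytic map $\tau:\mathcal U'\to G_\beta(F_S)$ with $\tau(\zeta_0)=1$ and $\tau(\zeta)\zeta_0=\zeta$. Take $\kappa'\in C_c^\infty(\mathcal U')$ with $\kappa'(\zeta_0)=1$. Lemma \ref{L:glue}, applied to $\mathrm{Lie}(Z')$ and $\zeta\mapsto\kappa'(\zeta)\,\tau(\zeta)f'$, gives $f''\in\cV$ with $\cL(f'')=\cL(f')$ and
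\[ f''_\zeta(g)=\kappa'(\zeta)\,f'_\zeta(\tau(\zeta)g)\qquad\text{for }\zeta\in Z'^*(F),\ g\in\bG(\A^S). \]
A rational $\zeta$ in $\mathcal U'$ is nonzero, so $\zeta=\gamma\zeta_0$ with $\gamma\in G_\beta(F)$. Then
\[ f'_\zeta(\tau(\zeta)g)=f'_{\zeta_0}(\gamma^{-1}\tau(\zeta)g),\qquad \gamma^{-1}\tau(\zeta)g\in U_\beta(F_S)\,\bG(\A^S), \]
and this vanishes by (\ref{E:step2}). Therefore $f''(g)=\sum_\zeta f''_\zeta(g)=0$ for all $g\in\bG(\A^S)$.

Since $\bG$ is simply connected or adjoint, it satisfies weak approximation \cite[Thm. 7.8]{PR}. So $\bG(F)\bG(\A^S)$ is dense in $\bG(\A)$, and $f''=0$. Thus $\cL(f)=\cL(f'')=0$.
\end{proof}

\begin{cor}\label{C:support}
Let $\pi$ be an automorphic representation of $G$, $v$ any place, and $\Sigma_0\in W(F_v)$ nondegenerate. Then $\pi_v$ has a nonzero $\Sigma_0$-functional if and only if $\pi$ supports a rational cube lying in $M(F_v)\Sigma_0$.
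\end{cor}

\begin{proof}
A nonzero Fourier coefficient restricts to a nonzero functional on a suitable copy of $\pi_v$ in $\pi$. Conversely, if $\pi$ supports no such cube, then (\ref{E:hyp}) holds with $S=\{v\}$ for every $f\in\pi$. So $\pi$ has no nonzero $(N(F_v),\e_{\Sigma_0})$-equivariant functional, and neither has $\pi_v$.
\end{proof}

\vskip 10pt
\section{\bf Fourier Coefficients of Theta Lifts}\label{S:theta}

Fix $C$ over $F$, a cube $\Sigma$ with $C_\Sigma\cong C$, and $\omega$, $\ell$ as in Theorem \ref{T:GSglobal}(iii). Note that $\ell\ne0$.

\subsection{\bf The minimal representation.}

\begin{prop}\label{P:min}
For every place $v$, the space of $\omega$-functionals on $\Pi_v$ has dimension $1$.
\end{prop}

\begin{proof}
By Theorem \ref{T:GSlocal}(i), this holds for finite $v$, and $\theta(\Pi)$ supports only elements of $\overline\Omega=\Omega\cup\{0\}$. Let $S$ be the set of archimedean places. Then $\ell=\ell_S\otimes\ell^S$, where $\ell^S$ spans the $\omega$-functionals on $\otimes_{v\notin S}\Pi_v$.

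The projectivization of $\Omega$ is a flag variety of $M_J^0$, and the central torus $\beta_0^\vee(\mathbb G_m)$ acts simply transitively on each punctured line. This has two consequences. First, $M_J^0(F)$ is transitive on $\Omega(F)$. Second, the stabilizer $R$ of $\omega$ in $M_J^0$ is connected, because $R\times\beta_0^\vee(\mathbb G_m)$ is a parabolic subgroup. The group $R(F)$ fixes $\ell$ and preserves $\C\ell^S$, so it preserves $\C\ell_S$. By real approximation \cite[Thm. 7.7]{PR}, so does $R(F_S)$.

Now let $\phi=\phi_S\otimes\phi^S$ with $\ell_S(\phi_S)=0$. If $m\omega=\gamma\omega$ with $m\in M_J^0(F_S)$ and $\gamma\in M_J^0(F)$, then $\gamma^{-1}m$ has $S$-component in $R(F_S)$. Hence
\[ \theta(\phi)_{\gamma\omega}(mg)=\ell(\gamma^{-1}mg\,\phi)=0\qquad\text{for }g\in G_J^0(\A^S). \]
By Theorem \ref{T:LG}, every $\omega$-functional on $\Pi_S$ vanishes on $\ker\ell_S$. These functionals therefore form a line, and so the same is true for each factor $\Pi_v$ of $\Pi_S$.
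\end{proof}

Thus $\ell=\otimes_v\ell_v$. By (\ref{E:iota}) and the proposition, there are characters $\mu_v$ of $H_\Sigma(F_v)$ with
\begin{equation}\label{E:mu}
\ell_v(t\,\iota(t)\,\phi)=\mu_v(t)\,\ell_v(\phi).
\end{equation}
At finite places these are the characters of Theorem \ref{T:GSlocal}(ii). The product $\mu=\prod_v\mu_v$ is trivial on $H_\Sigma(F)$, by the equivariance of $\theta$. By real approximation for the torus $H_\Sigma^0$, it is then trivial on $H_\Sigma^0(\A)$.

\subsection{\bf Restriction to the stabilizer.}

\begin{prop}\label{P:onto}
For irreducible $\rho\subset V_C[\chi]$, one has $\cF_\Sigma(\Theta_C(\rho))=\mu\bar\rho$, as spaces of functions on $H_\Sigma(\A)=H_C(\A)$. Consequently $\cF_\Sigma$ maps $\Theta_C(V_C[\chi])$ onto $V_C[\chi]$.
\end{prop}

\begin{proof}
Replacing $h$ by $\iota(t)h$ in (\ref{E:FC}) and using (\ref{E:mu}), we find
\[ \theta(\phi,\xi)_\Sigma(t)=\mu(t)\int_{H_C(\A)}\ell(h\phi)\,\overline{\xi(\iota(t)h)}\,dh . \]
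This function of $t$ is a uniform limit of elements of $\mu\bar\rho$, and it is fixed by an open compact subgroup of the finite adelic points. The vectors of $\mu\bar\rho$ fixed by such a subgroup form a finite-dimensional space, so the function lies in $\mu\bar\rho$. For the same reason the inclusion $\cF_\Sigma(\Theta_C(\rho))\subset\mu\bar\rho$ persists after completion. The image is a nonzero submodule, so it is all of $\mu\bar\rho$. Finally, $V_C[\chi]$ is stable under complex conjugation and under multiplication by $\mu$.
\end{proof}

\vskip 10pt
\section{\bf Near Equivalence Classes and Multiplicity Formula}\label{S:NE}

Throughout this section, $\psi=\psi(K,\chi)$ is fixed.

\subsection{\bf Comparison over a genus.}\label{SS:genus}
Let $\Sigma\in W(F)$ be nondegenerate. Choose representatives $\Sigma_1=\Sigma,\Sigma_2,\dots,\Sigma_r$ of the $M(F)$-orbits in its genus, and $m_i\in M(\A)$ with $m_i\Sigma=\Sigma_i$ and $m_1=1$. Put
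\[ D(f)=\big(\cF_{\Sigma_1}(m_1f),\dots,\cF_{\Sigma_r}(m_rf)\big). \]

\begin{prop}\label{P:adelic}
Let $\cV$ be a finite sum of automorphic representations belonging to $\psi$. Then every $\cL\in\Hom_{N(\A)}(\cV,\e_\Sigma)$ vanishes on the kernel of $D$.
\end{prop}

\begin{proof}
Suppose $D(f)=0$ and $\cL(f)\ne0$. Choose a finite set $S$, containing the archimedean places, such that for $v\notin S$ the form $f$ is $G(\cO_v)$-fixed and every summand of $\cV$ has local component $\pi_v=\pi(K_v,\chi_v)$. Under $G(\A^S)$, the form $f$ generates a copy of $\pi^S=\otimes_{v\notin S}\pi_v$, in which it is the spherical vector.

Since $\cL(f)\neq0$, the spherical vector has nonzero image in $(\pi_v)_{N,\Sigma}$ for all $v\notin S$. By Theorem \ref{T:GSlocal}(iii) and (iv), it follows that for $v\notin S$:
\begin{itemize}
\item[(a)] $(\pi_v)_{N,\Sigma'}=0$ for nondegenerate $\Sigma'\notin M(F_v)\Sigma$;
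\item[(b)] $(\pi_v)_{N,\Sigma}$ is irreducible under $H_\Sigma(F_v)$, and so is spanned by the $H_\Sigma(F_v)$-translates of the spherical vector.
\end{itemize}

We now verify (\ref{E:hyp}) for $\Sigma_0=\Sigma$. Let $\Sigma'\in W(F)$ and $m\in M(F_S)$ satisfy $m\Sigma=\Sigma'$ in $W(F_S)$, and let $g\in G(\A^S)$. If $\Sigma'$ is not in the genus of $\Sigma$, then $f_{\Sigma'}=0$ by (a). Otherwise $\Sigma'=\gamma\Sigma_i$ with $\gamma\in M(F)$, and
\[ f_{\Sigma'}(mg)=f_{\Sigma_i}(\gamma^{-1}mg)=f_{\Sigma_i}(m_ih_Sg') \]
for some $h_S\in H_\Sigma(F_S)$ and $g'\in G(\A^S)$. The map $\varphi\mapsto\varphi_{\Sigma_i}(m_ih_S)$ is a $\Sigma$-functional on $\pi^S$. By (b), its value at $g'f$ is a linear combination of the numbers $f_{\Sigma_i}(m_ih_Sh)$ with $h\in H_\Sigma(\A^S)$. These vanish, because $m_iH_\Sigma(\A)=H_{\Sigma_i}(\A)m_i$ and $D(f)=0$. Theorem \ref{T:LG} now gives $\cL(f)=0$, a contradiction.
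\end{proof}

\begin{cor}\label{C:compare}
Let $\pi$ be an automorphic representation and $\cV'$ a sum of automorphic representations, all belonging to $\psi$. If there are $f\in\pi$ and $f'\in\cV'$ with $D(f)=D(f')$ and $f_\Sigma(1)\ne0$, then $\pi\subset\cV'$.
\end{cor}

\begin{proof}
We may assume that $\cV'$ is a finite sum. If $\pi\not\subset\cV'$, the sum $\pi+\cV'$ is direct. It then carries the $\Sigma$-functional which is $\varphi\mapsto\varphi_\Sigma(1)$ on $\pi$ and zero on $\cV'$. This functional does not vanish on $f-f'$, contrary to the proposition.
\end{proof}

\subsection{\bf Exhaustion.}

\begin{thm}\label{T:exhaust}
Every automorphic representation $\pi$ belonging to $\psi$ is contained in $V[\psi]$. In particular $\cA_{2,\psi}(G)=V[\psi]$.
\end{thm}

\begin{proof}
By Theorem \ref{T:GSlocal}(iii), (iv) and Corollary \ref{C:support}, there are a nondegenerate $\Sigma\in W(F)$ and $f\in\pi$ with $f_\Sigma(1)\ne0$. We use the notation of \S\ref{SS:genus} and put $C_i=C_{\Sigma_i}$. These algebras are of type $K$, since this is so at almost all places.

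We claim that $\cF_{\Sigma_i}(\pi)\subset V_{C_i}[\chi]$. Suppose that a Hecke character $\chi'$ occurs in the Fourier expansion of $\varphi_{\Sigma_i}$ on the compact group $H^0_{\Sigma_i}(F)\backslash H^0_{\Sigma_i}(\A)$, for some $\varphi\in\pi$. Then $\chi'_v$ is a quotient of $(\pi_v)_{N,\Sigma_i}$ at every finite place. So $\chi'_v=\chi_v^{\pm1}$ for almost all $v$, and $\chi'=\chi^{\pm1}$ by Theorem \ref{T:GSglobal}(i). This proves the claim.

By Proposition \ref{P:onto}, there are $f_i\in\Theta_{C_i}(V_{C_i}[\chi])$ with $\cF_{\Sigma_i}(m_if_i)=\cF_{\Sigma_i}(m_if)$. By Theorem \ref{T:GSglobal}(iii), $(f_i)_{\Sigma_j}=0$ for $j\ne i$. Hence $D(f)=D(f_1+\dots+f_r)$, and Corollary \ref{C:compare} applies.
\end{proof}

\subsection{\bf Irreducibility and local components.}
To decompose $V[\psi]$, we need to control its archimedean components. The same method does this.

\begin{prop}\label{P:components}
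Let $C$ be of type $K$ and let $\rho\subset V_C[\chi]$ be irreducible.
\begin{itemize}
\item[(i)] $\pi=\Theta_C(\rho)$ is irreducible. If each $V_C[\chi]$ is written as a direct sum of irreducibles, then $V[\psi]$ is the direct sum of their theta lifts.
\item[(ii)] Let $v$ be any place and $\Sigma'\in W(F_v)$ nondegenerate. The space of $\Sigma'$-functionals on $\pi_v$ is dual to the $H_{\Sigma'}(F_v)$-module $\mu_v\bar\rho_v$ if $C_{\Sigma'}\cong C_v$, and is zero otherwise.
\item[(iii)] For any place $v$, the isomorphism class of $\pi_v$ depends only on $(C_v,\rho_v)$, and it determines this pair.
\end{itemize}
\end{prop}

\begin{proof}
Fix $\Sigma$ with $C_\Sigma\cong C$. On $\Theta_C(\rho)$, the map $D$ reduces to its first component $\cF_\Sigma$.
\vskip 5pt

(i) The module $\Theta_C(\rho)$ is semisimple, being square-integrable. Each irreducible submodule belongs to $\psi$, so it supports a nondegenerate cube, which must lie in $M(F)\Sigma$. By Proposition \ref{P:onto}, its image under $\cF_\Sigma$ is all of $\mu\bar\rho$. So any two irreducible submodules coincide, by Corollary \ref{C:compare}. If one of the lifts lay in the sum of the others, then applying $\cF_\Sigma$ would contradict the directness of the decomposition of $V_C[\chi]$.
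\vskip 5pt

(ii) The vanishing follows from Corollary \ref{C:support}, so we may take $\Sigma'=\Sigma$. Let $\pi^v$ be the product of the local components away from $v$. Let $B_v$ and $B^v$ be the quotients of $\pi_v$ and $\pi^v$ by the common kernels of their $\Sigma$-functionals; both are nonzero. Consider the map from the algebraic tensor product $\pi_v\otimes\pi^v$ onto $B_v\otimes B^v$. By Proposition \ref{P:adelic}, it factors through $\cF_\Sigma$. Thus $B_v\otimes B^v$ is a nonzero subquotient of the irreducible $H_\Sigma(\A)$-module $\mu\bar\rho$, and $B_v\cong\mu_v\bar\rho_v$.
\vskip 5pt

(iii) For finite $v$ we have $\pi_v\cong\theta_{C_v}(\rho_v)$ by Theorem \ref{T:GSlocal}(iii). For archimedean $v$, let $\mathcal W_v$ be the span of the functions
\[ w_{\phi_v,\xi_v,\xi^*}(g)=\int_{H_C(F_v)}\ell_v(gh\phi_v)\,\overline{\xi^*(h\xi_v)}\,dh,\qquad g\in G(F_v), \]
where $\phi_v$ lies in the Harish-Chandra module of $\Pi_v$, $\xi_v\in\rho_v$ and $\xi^*\in\rho_v^*$. The integrals converge absolutely, by Fubini's theorem and the integrability of $\ell(h\phi)$. By Proposition \ref{P:min}, $\ell_v$ is determined by $\omega$ up to a scalar. Any other choice of $(\Sigma,\omega)$ over $F_v$ is conjugate to ours under $M(F_v)\times H_C(F_v)$, and changes $\mathcal W_v$ by a left translation. So the isomorphism class of $\mathcal W_v$ under right translation depends only on $(C_v,\rho_v)$.

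In (\ref{E:FC}), fix the components of $\phi$ and $\xi$ away from $v$, in such a way that the result is not identically zero on $G(F_v)$. Integration over $H_C(\A^v)$ then produces a nonzero $\xi^*$ such that $\theta(\phi,\xi)_\Sigma$ restricts on $G(F_v)$ to $w_{\phi_v,\xi_v,\xi^*}$ for all $\phi_v$ and $\xi_v$. For this $\xi^*$, these functions thus span a nonzero $\pi_v$-isotypic module. By (\ref{E:mu}), left translation by $t\in H_\Sigma(F_v)$ replaces $\xi^*$ by a multiple of $\xi^*\circ\rho_v(\iota(t))$, and these functionals span $\rho_v^*$. Hence $\mathcal W_v$ is nonzero and $\pi_v$-isotypic. This proves the first assertion. The second follows from (ii), since $\mu_v$ depends only on $C_v$.
\end{proof}

\subsection{\bf Multiplicity formula.}
At an archimedean place $v$, every pair $(C_v,\rho_v)$ in Theorem \ref{T:GSglobal}(iv) is the localization of a global pair. Indeed, by \cite[Lemmas 15.4, 15.5]{GS}, $C_v$ comes from a global $C$ of type $K$ with $H_C(F)\ne H_C^0(F)$. There are at most two choices of $\rho_v$. When there are two, we pass from one to the other by twisting with a sign character of $H_C(\A)$ which is nontrivial exactly at $v$ and at one finite place.

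We may therefore define $\theta_{C_v}(\rho_v)$ at all places by Proposition \ref{P:components}(iii). By construction it is an irreducible quotient of the local theta lift of $\rho_v$, so at real places it is the representation computed in \cite{GLPS}. Put
\[ \pi_\eta=\otimes_v\theta_{C_v}(\rho_v),\qquad\text{where }(C_v,\rho_v)=j_v(\eta_v). \]

\begin{thm}\label{T:AMF}
The representations $\pi_\eta$ are irreducible and pairwise nonisomorphic, and
\[ \cA_{2,\psi}(G)\cong\bigoplus_\eta m_\eta\cdot\pi_\eta . \]
Moreover, $\dim\Hom(\pi_\eta,\cA(G))=m_\eta$ for every $\eta$.
\end{thm}

\begin{proof}
Proposition \ref{P:components} gives the first assertion. Together with Theorem \ref{T:GSglobal}(iv), it also gives $V[\psi]\cong\bigoplus m_\eta\pi_\eta$. Each $\pi_\eta$ is nearly equivalent to the one with $\eta$ trivial, which occurs in $V[\psi]$. The remaining assertions now follow from Theorem \ref{T:exhaust}.
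\end{proof}

\vskip 10pt
\section{\bf Unramified Representations}\label{S:local}

In this section only, $F$ is a nonarchimedean local field of characteristic $0$, with ring of integers $\cO$, uniformizer $\varpi$ and odd residue cardinality $q$. The \'etale cubic algebra $E$ is unramified, and $\e$ has conductor $\cO$. Our goal is the following result.

\begin{thm}\label{T:local}
Let $\pi$ be an irreducible representation of $G(F)$ with a nonzero $G(\cO)$-fixed vector $f_0$. Assume that
\begin{itemize}
\item[(a)] $\pi_{N,\Sigma}=0$ for all nondegenerate $\Sigma$ with $\ord\Delta(\Sigma)$ odd;
\item[(b)] $f_0$ has nonzero image in $\pi_{N,(0,1,0,b)}$ for some $b\in\cO^\times$.
\end{itemize}
Then $\pi\cong\pi(K,\chi)$ for an unramified quadratic algebra $K$ and an unramified quasi-character $\chi$ of $T_K(F)$.
\end{thm}

We fix such a $\pi$ until the end of \S\ref{SS:mixed}.

\subsection{\bf A Fourier--Jacobi module.}
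Let $\tilde I(\nu)$ be the genuine principal series of $\Mp_2(F)$ obtained by normalized induction from the product of a quasi-character $\nu$ with the Weil index. We recall some facts from \cite{GPS,Wd}. The representation $\tilde I(\nu)$ has Whittaker functionals for all four square classes of additive characters. It is irreducible unless $\nu^2=|\cdot|^{\pm1}$. If $\nu^2=|\cdot|$, its only proper nonzero submodule is a special representation, which has Whittaker functionals for three classes. In particular:
\begin{equation}\label{E:mp}
\begin{array}{c}
\text{if a nonzero submodule of $\tilde I(\nu)$ has no Whittaker functionals}\\
\text{for two of the classes, then $\nu^2=|\cdot|^{-1}$.}
\end{array}
\end{equation}

For $u\in E^\times$, let $\e_u$ be the character $x_{2\alpha+\beta}(z)\mapsto\e(\Tr(uz))$, extended trivially on other root subgroups as needed. Put $A_u=\pi_{N,(0,u,0,0)}$. This is a module for $\beta^\vee(F^\times)$.

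\begin{lemma}\label{L:FJ}
Every vector of $A_u$ generates a finite-dimensional $\beta^\vee(F^\times)$-module, and every eigencharacter has square $|\cdot|^4$. Moreover $A_1\neq0$.
\end{lemma}

\begin{proof}
The group $G_\beta\ltimes U_\alpha U_{\alpha+\beta}U_{2\alpha+\beta}Z'$ acts on $\pi_{U_{2\alpha+\beta}Z',\e_u}$. The character $\e_u$ takes the value $\e(\pm\Tr(u\,(z\times z')))$ on $[x_\alpha(z),x_{\alpha+\beta}(z')]$, where $\times$ is the cross product of $E$. The ternary form $\Tr(u\,(z\times z'))$ has determinant $2N_{E/F}(u)$ up to a unit. So the action is that of a Jacobi group, and the Stone--von Neumann theorem gives
\[ \pi_{U_{2\alpha+\beta}Z',\e_u}\cong C_c^\infty(U_\alpha)\otimes\mathcal J_u . \]
Here $C_c^\infty(U_\alpha)$ is the Weil representation of a ternary quadratic space, and $\mathcal J_u$ is a genuine smooth representation of the double cover $\Mp_2(F)$ of $G_\beta(F)$.

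The $U_{\alpha+\beta}$-coinvariants of $C_c^\infty(U_\alpha)$ are given by evaluation at $0$. On this line $U_\beta$ acts trivially, and $\beta^\vee(t)$ acts by $|t|^{3/2}$ times a Weil index. Hence
\begin{equation}\label{E:FJ}
\pi_{N,(0,u,0,b)}\cong(\mathcal J_u)_{U_\beta,\,\e(b\,\cdot)}\qquad\text{for all }b\in F.
\end{equation}
For $b=0$, the actions of $\beta^\vee(t)$ on the two sides differ by the factor just described. By (a) and (\ref{E:disc}), no subquotient of $\mathcal J_u$ has a Whittaker functional for the two classes of $b$ with $\ord(bN_{E/F}(u))$ odd.

Let $\mathcal J'\subset\mathcal J_u$ be a finitely generated submodule. Its Jacquet module $\mathcal J'_{U_\beta}$ is a finitely generated smooth module for the preimage of the diagonal torus, which is commutative. By Nakayama's lemma, each character in its support is a quotient, and thus gives a nonzero map $\mathcal J'\to\tilde I(\nu)$. By (\ref{E:mp}), $\nu^2=|\cdot|^{-1}$. So the support is finite, and $\mathcal J'_{U_\beta}$ is finite-dimensional. The corresponding eigencharacters on $A_u$ are $\nu|\cdot|^{1+3/2}$ times a product of two Weil indices. That product is a quadratic character, so the first assertion follows.

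For $u=1$ the ternary form is unimodular. By (b), the image of $f_0$ in $C_c^\infty(U_\alpha)\otimes\mathcal J_1$ is nonzero. It is fixed by the integral Heisenberg group, so it has the form $1_{U_\alpha(\cO)}\otimes f_1$, and then $f_1\ne0$ is fixed by $\SL_2(\cO)$. Thus $\mathcal J_1$ has a spherical irreducible subquotient. This has a nonzero Jacquet module, so $A_1\ne0$ by (\ref{E:FJ}).
\end{proof}

\subsection{\bf Exchange of roots.}
Let $r_N(\pi)$ be the normalized Jacquet module. We call a representation of $M(F)$ \emph{generic} if it has a Whittaker functional for some Whittaker datum.

\begin{lemma}\label{L:exchange}
The module $r_N(\pi)$ has a generic irreducible subquotient. On any such subquotient, $\beta_0^\vee(F^\times)$ acts by a character whose square is $|\cdot|^{-4}$.
\end{lemma}

\begin{proof}
A Weyl element taking $\beta_0$ to $\beta$ conjugates $P$ to a parabolic whose Levi factor has roots $\pm(2\alpha+\beta)$ and whose unipotent radical is
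\[ N'=U_{-3\alpha-\beta}U_{-\alpha}U_{\alpha+\beta}Z\,U_\beta . \]
The square root of its modular character is $|t|^5$ on $\beta^\vee(t)$. By Lemma \ref{L:FJ}, it suffices to show that, as $\beta^\vee(F^\times)$-modules,
\[ (\pi_{N'})_{U_{2\alpha+\beta},\e_u}\cong A_u\otimes|\cdot| . \]

Let $B$ be the module of $\e_u$-coinvariants of $\pi$ for the group $U_\beta U_{\alpha+\beta}U_{2\alpha+\beta}Z$. The groups $X=U_{3\alpha+\beta}$ and $U_{-\alpha}$ act on $B$, and $[x_{3\alpha+\beta}(s),x_{-\alpha}(z)]$ acts as $\e(\pm s\Tr(uz))$. So $X$ and the line $Y=x_{-\alpha}(Fu^{-1})$ act through a Heisenberg group. By the Stone--von Neumann theorem, integration over $Y$ gives an isomorphism $B_Y\to B_X=A_u$. Since $\beta^\vee(t)$ dilates $Y$ by $t$, we obtain $B_Y\cong A_u\otimes|\cdot|$.

Thus each vector of $B_Y$ lies in a finite-dimensional $\beta^\vee(F^\times)$-stable subspace. This subspace is fixed by an open subgroup of $U_{-\alpha}$, hence by all $\beta^\vee(F^\times)$-conjugates of that subgroup, hence by $U_{-\alpha}$. So $B_Y=B_{U_{-\alpha}}$. The group $U_{-3\alpha-\beta}$ acts on the latter space and is also dilated by $\beta^\vee(t)$, so it acts trivially for the same reason. Therefore $B_Y=(\pi_{N'})_{U_{2\alpha+\beta},\e_u}$.
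\end{proof}

\subsection{\bf Exponents.}
Write $E=\prod_iE_i$ as a product of fields, of degrees $d_i$. The simple relative roots of $G$ are $\beta$ and one root $\alpha_i$ for each factor. We record an unramified character $\lambda$ of the maximal torus $T(F)$ as $(x;y_i)$, where
\[ \lambda(\beta^\vee(\varpi))=q^{-x},\qquad\lambda(\alpha_i^\vee(\varpi))=q^{-y_i},\qquad x,y_i\in\C\big/\tfrac{2\pi\sqrt{-1}}{\log q}\Z . \]
Let $\epsilon$ be the element of order $2$ in this group. The simple reflections are
\[ s_0:(x;y_i)\mapsto(-x;\,y_i+d_ix),\qquad s_i:\ x\mapsto x+y_i,\ \ y_i\mapsto-y_i, \]
where $s_i$ fixes $y_j$ for $j\ne i$. We have $\lambda(\beta_0^\vee(\varpi))=q^{-c}$ with $c=c(\lambda)=2x+\sum y_i$. Let $\cE$ be the set of exponents of $\pi$, that is, of characters in its normalized Jacquet module for the Borel subgroup. We call $\lambda$ \emph{positive} if $\re y_i\geq0$ for all $i$.

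\begin{lemma}\label{L:rules}
The set $\cE$ contains a positive element. Moreover, for $\lambda=(x;y_i)\in\cE$:
\begin{itemize}
\item[(i)] If $x\ne-1$, then $s_0\lambda\in\cE$. If $y_i\neq-d_i$, then $s_i\lambda\in\cE$.
\item[(ii)] If $x=0$, then $s_i\lambda\in\cE$ for all $i$.
\item[(iii)] If $y_i\ne-d_i$ for all $i$, then $c(\lambda)\in\{-2,-2+\epsilon\}$.
\item[(iv)] If $\lambda$ is positive, then either $x=-1$ and $\re y_i=0$ for all $i$, or $y_i+d_i(x+1)=0$ for some $i$.
\end{itemize}
\end{lemma}

\begin{proof}
An irreducible representation of $M(F)$ is generic if and only if no factor $\SL_2(E_i)$ acts trivially on it. An infinite-dimensional constituent of a principal series of $\SL_2(E_i)$ has an exponent of nonnegative real part. So the generic subquotient in Lemma \ref{L:exchange} provides a positive exponent.
\vskip 5pt

(i) By Frobenius reciprocity, $\pi$ embeds in the principal series induced from $\lambda$, and its image contains the spherical vector. We may assume $x\neq0$, respectively $y_i\neq0$. Then the rank one intertwining operator is holomorphic at $\lambda$. Under the stated condition it is nonzero on the spherical vector, by the Gindikin--Karpelevich formula \cite[Thm. 3.1]{C}.
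\vskip 5pt

(ii) By (i), we may assume $y_i=-d_i$. The principal series induced from $\lambda$ to the Levi subgroup with root $\beta$ is irreducible, so it is a subquotient of the Jacquet module of $\pi$. By Frobenius reciprocity and Schur's lemma, its own Jacquet module is a nonsplit extension of $\lambda$ by $\lambda$. The extension is given by a nonzero homomorphism $T(F)\to\C$ trivial on the center of that Levi subgroup, thus by a multiple of $\ord\circ\beta$. Hence $\alpha_i^\vee(\varpi)$ does not act as a scalar on the generalized $\lambda$-eigenspace of the Jacquet module of $\pi$.

Suppose $s_i\lambda\notin\cE$. In the Jacquet module of $\pi$ for the Levi subgroup with root $\alpha_i$, consider the summand with cuspidal support $\lambda$. It has no Steinberg constituent, so all its constituents are characters. It is thus finite-dimensional, and $\SL_2(E_i)$ acts trivially on it. Then $\alpha_i^\vee(\varpi)$ does act as a scalar on the generalized $\lambda$-eigenspace, a contradiction.
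\vskip 5pt

(iii) The module $r_N(\pi)$ maps nontrivially to the principal series of $M(F)$ induced from $\lambda$. By the hypothesis, this has no nonzero vector fixed by a factor $\SL_2(E_i)$. So its irreducible submodules are generic, and Lemma \ref{L:exchange} applies.
\vskip 5pt

(iv) By (iii), $\re x=-1-\frac12\sum\re y_i\le-1$. This settles the case $x=-1$. Otherwise $s_0\lambda\in\cE$, and $c(s_0\lambda)=c(\lambda)-x$ has real part at least $-1$. So $s_0\lambda$ fails the hypothesis of (iii).
\end{proof}

\subsection{\bf Satake parameters.}\label{SS:satake}
Let $t$ be the Satake parameter of $\pi$. To prove Theorem \ref{T:local}, it suffices to find a nilpotent $X\in\mathfrak{so}_8(\C)$ of Jordan type $(3,3,1,1)$ with $\Ad(t)X=qX$. Indeed, $X$ then lies in an $\mathfrak{sl}_2$-triple $(X,h,Y)$ with $\Ad(t)h=h$ and $\Ad(t)Y=q^{-1}Y$. The element $s=t\,q^{-h/2}$ centralizes the triple, and defines $K$ and $\chi$ as in \S\ref{SS:param}.

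Such an $X$ exists if an exponent of $\pi$ is Weyl conjugate to
\begin{equation}\label{E:good}
(1+\delta;\,-d_i),\qquad\delta\in\{0,\epsilon\}.
\end{equation}
In that case we may take $t=t_0\rtimes\mathrm{Frob}$, where the three outer simple roots of the dual group and its highest root all take the value $q$ on $t_0$. The sum $X$ of the corresponding root vectors is fixed by the pinned automorphisms. It is regular in $\mathfrak{so}_4\oplus\mathfrak{so}_4$, and so has the required type.

We now take a positive $\lambda\in\cE$, put $\delta=c(\lambda)+2\in\{0,\epsilon\}$, and go through the three possibilities for $E$. The references (i)--(iv) are to Lemma \ref{L:rules}.

\subsection{\bf Case 1: $E$ is a field.}
Here $2(x+1)+y=\delta$. By (iv), $\lambda$ is $(-1;\delta)$ or $(-1+\delta;\delta)$. These are exchanged by $s_1$, and $s_0(-1+\delta;\delta)=(1+\delta;-3)$ is of the form (\ref{E:good}).

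\subsection{\bf Case 2: $E=F^3$.}
By (iv), $x=-1$ or $x+y_i=-1$ for some $i$. So $\lambda\circ\gamma^\vee=|\cdot|^{-1}$ for a root $\gamma$ occurring in $N/Z$. If $\delta=0$, the same holds for $\beta_0-\gamma$. These two roots form a basis of a subsystem of type $A_2$, and we take for $X$ the sum of the two corresponding root vectors of the dual group.

Let $\delta=\epsilon$. If $x=-1$, we replace $\lambda$ by $s_1s_2s_3\lambda$, which is a positive exponent with first entry $-1+\epsilon$. So after renumbering we may assume
\[ x=-1-y_1,\qquad y_1\ne0,\qquad y_1=y_2+y_3+\epsilon . \]
Suppose that $y_2\ne\epsilon$ and $y_3\neq\epsilon$. Then by (i), all of the following lie in $\cE$:
\begin{align*}
s_0\lambda&=(1+y_1;\,-1,\,-1-y_3+\epsilon,\,-1-y_2+\epsilon),\\
s_2s_3s_0\lambda&=(-1+\epsilon;\,-1,\,1+y_3+\epsilon,\,1+y_2+\epsilon),\\
s_0s_2s_3s_0\lambda&=(1+\epsilon;\,-2+\epsilon,\,y_3,\,y_2).
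\end{align*}
The last one has $\re c\geq0$, which contradicts (iii). We may thus assume $y_3=\epsilon$, so that $\lambda=(-1-y;y,y,\epsilon)$ with $y\ne0$. Applying (iv) to the positive exponent $s_3\lambda=(-1-y+\epsilon;y,y,\epsilon)$ gives $y=\epsilon$. Then $s_0\lambda=(1+\epsilon;-1,-1,-1)$ is of the form (\ref{E:good}).

\subsection{\bf Case 3: $E=F\times E_2$ with $E_2$ a field.}\label{SS:mixed}
We use the coordinates of the quasi-split $\mathrm{SO}_8$, writing $\lambda=[e_1,e_2,e_3]$ with
\[ y_1=e_1-e_2,\qquad x=e_2-e_3,\qquad y_2=2e_3,\qquad c=e_1+e_2 . \]
The $e_j$ are determined up to adding $\epsilon$ to all three. The reflections $s_1$ and $s_0$ transpose adjacent entries, and $s_2$ changes the sign of $e_3$. The Satake parameter is the image of a semisimple element of $\mathrm O_8(\C)$ with eigenvalues $q^{\pm e_1},q^{\pm e_2},q^{\pm e_3},1,-1$. Suppose that, up to order and signs, $\lambda$ is
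\begin{equation}\label{E:good2}
[z-1,z,z+1]\quad\text{or}\quad[1,1+\epsilon,z].
\end{equation}
Then this element is conjugate to $(\tau_1\otimes\mathrm{diag}(q,1,q^{-1}))\oplus\tau_2$ with $\tau_1,\tau_2\in\mathrm O_2(\C)$, and $X$ exists.

Put $z=e_3$, so that $\re z\geq0$. By (iv), either $2e_2=-2$ or $z-1\in\{e_1,e_2\}$.
\vskip 5pt

Suppose first that $2e_2=-2$. We may assume $\lambda=[-1+\delta,-1,z]$. If $\delta=\epsilon$ or $z=0$, this is of the form (\ref{E:good2}). Otherwise (i) shows that $[-1,z,-1]$ and $[z,-1,-1]$ lie in $\cE$. By (ii), so does $[z,-1,1]$. It has $y_1=z+1$, $y_2=2$ and $\re c\geq-1$, which contradicts (iii).
\vskip 5pt

Suppose now that $z-1\in\{e_1,e_2\}$. If $e_2=z-1$, then $x=-1$ and $\re y_1=0$, and we replace $\lambda$ by the positive exponent $s_1\lambda$. Thus
\[ \lambda=[z-1,\,-z-1+\delta,\,z]. \]
If $\delta=0$ or $2z=0$, this is of the form (\ref{E:good2}). We rule out the two remaining possibilities, in which $\delta=\epsilon$.
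\begin{itemize}
\item If $2z=\epsilon$, then $s_2\lambda=[z-1,z-1,z+\epsilon]$ is a positive exponent which violates (iv).
\item If $2z\notin\{0,\epsilon\}$, then (i) allows us to apply $s_0$, $s_2$, $s_0$ in turn. This gives the exponent $[z-1,z+1+\epsilon,z]$. It has $y_1=-2+\epsilon$, $y_2=2z$ and $\re c\geq0$, which contradicts (iii).
\end{itemize}
This completes the proof of Theorem \ref{T:local}. \qed

\subsection{\bf Nonunitary characters.}
The quasi-character in Theorem \ref{T:local} need not be unitary. We therefore extend a part of Theorem \ref{T:GSlocal}.

\begin{prop}\label{P:nonunitary}
Let $K$ and $\chi$ be unramified, and let $\Sigma$ be nondegenerate. If a character $\chi'$ of $H^0_\Sigma(F)$ is a quotient of $\pi(K,\chi)_{N,\Sigma}$, then $C_\Sigma$ is of type $K$ and $\chi'=\chi^{\pm1}$.
\end{prop}

\begin{proof}
Let $\Pi_K$ be the sum of the $\Pi_C$, taken over the finitely many $C$ of type $K$ and the two identifications $H_C^0\cong T_K$. We claim that $\pi(K,\chi)\boxtimes\chi$ is a subquotient of the $G(F)\times T_K(F)$-module $\Pi_K$.

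Let $\mathcal H$ be the spherical Hecke algebra of $G(F)\times T_K(F)$, and $\nu_\chi$ its character on $\pi(K,\chi)\boxtimes\chi$. This depends algebraically on $\chi$, which varies in a complex torus $\mathcal T$. For a spherical vector $\phi\in\Pi_K$, the set $\mathcal T_\phi$ of those $\chi$ for which $\nu_\chi$ kills the annihilator of $\phi$ is Zariski closed. Let $\phi$ run over a countable basis of the spherical vectors. By Theorem \ref{T:GSlocal}(iv), the sets $\mathcal T_\phi$ cover the compact torus of unitary characters. A proper Zariski closed subset meets this torus in a null set, so $\mathcal T_\phi=\mathcal T$ for some $\phi$. Then every $\nu_\chi$ is a quotient of $\mathcal H\phi$, and the claim follows.

By exactness, $\chi'\boxtimes\chi$ is a subquotient of $(\Pi_K)_{N,\Sigma}$. By Theorem \ref{T:GSlocal}(ii), this module is zero unless $C_\Sigma$ is of type $K$. In that case it is a finite sum of copies of $C_c^\infty(T_K(F))$, on each of which $H_\Sigma^0(F)$ acts through one of its two identifications with $T_K(F)$. Hence $\chi'=\chi^{\pm1}$.
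\end{proof}

\vskip 10pt
\section{\bf Distinguished Representations}\label{S:main}

We return to a cubic extension $E/F$ of number fields.

\subsection{\bf Main global theorem.}

\begin{thm}\label{T:main}
For an irreducible submodule $\pi\subset\cA(G)$, the following are equivalent:
\begin{itemize}
\item[(i)] $\pi\subset V[\psi]$ for some $\psi=\psi(K,\chi)$.
\item[(ii)] $\pi$ supports at least one, and only finitely many, $M(F)$-orbits of nondegenerate cubes.
\item[(iii)] The discriminants of the nondegenerate cubes supported by $\pi$ form a finite nonempty subset of $F^\times/F^{\times2}$.
\item[(iv)] $\pi_v$ is a local theta lift for all $v$ in a set of finite places of positive upper Dirichlet density.
\item[(v)] $\pi_v$ is a local theta lift for all $v$ in a set $\mathcal P$ of finite places, such that only finitely many quadratic extensions of $F$ split at every place of $\mathcal P$.
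\end{itemize}
\end{thm}

\begin{proof}
Assume (i). Then $\pi_v$ is a local theta lift for almost all $v$, which gives (iv). By Corollary \ref{C:support}, $\pi$ supports a nondegenerate cube. Since $\pi$ lies in a finite sum of lifts $\Theta_C(\rho)$, Theorem \ref{T:GSglobal}(iii) gives (ii). Clearly (ii) implies (iii).

The places which split in $n$ independent quadratic extensions have density $2^{-n}$, so (iv) implies (v). Assume (v). Then $\mathcal P$ is nonempty, so $\pi$ supports a nondegenerate cube by Corollary \ref{C:support}. By Theorem \ref{T:GSlocal}(iii), any two such cubes are $M(F_v)$-conjugate for all $v\in\mathcal P$. The ratio of their discriminants is then a square at every place of $\mathcal P$, and (iii) follows.
\vskip 5pt

It remains to deduce (i) from (iii). Choose a nondegenerate $\Sigma$ and $f\in\pi$ with $f_\Sigma(1)\ne0$. Let $K$ be the type of $C_\Sigma$. Let $\chi$ be a Hecke character occurring in the Fourier expansion of $f_\Sigma$ on the compact group $H^0_\Sigma(F)\backslash H^0_\Sigma(\A)$. Then $\chi_v$ is a quotient of $(\pi_v)_{N,\Sigma}$ for all finite $v$.

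For almost all $v$, the discriminants in (iii) all have even valuation. So $\pi_v$ satisfies hypothesis (a) of Theorem \ref{T:local}, by Corollary \ref{C:support}. For almost all $v$, the form $f$ is $G(\cO_v)$-fixed, so the spherical vector has nonzero image in $(\pi_v)_{N,\Sigma}$. By Lemma \ref{L:lang} and (\ref{E:disc}), $\Sigma$ is $M(\cO_v)$-conjugate to $(0,1,0,b)$ for a unit $b$, again for almost all $v$. So hypothesis (b) holds too.

Thus for almost all $v$, we have $\pi_v\cong\pi(K',\chi')$ for some unramified local data $K'$ and $\chi'$. By Proposition \ref{P:nonunitary}, $K'\cong K_v$ and $\chi'=\chi_v^{\pm1}$. Hence $\pi$ belongs to $\psi(K,\chi)$, and Theorem \ref{T:exhaust} gives (i).
\end{proof}

\begin{cor}\label{C:dist}
An automorphic representation $\pi$ of $G$ supports exactly one orbit of nondegenerate cubes, the one corresponding to $C$, if and only if $\pi=\Theta_C(\rho)$ for an irreducible $\rho\subset\cA(H_C)$. The subspace $\rho$ is then unique.
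\end{cor}

\begin{proof}
By Theorem \ref{T:GSglobal}(i), an irreducible $\rho\subset\cA(H_C)$ lies in some $V_C[\chi]$. So the ``if'' part and the uniqueness follow from Theorem \ref{T:GSglobal}(iii) and Proposition \ref{P:onto}.

Conversely, suppose that $\pi$ supports only the orbit of $\Sigma$, with $C_\Sigma\cong C$. By the theorem, $\pi$ belongs to some $\psi(K,\chi)$. As in the proof of Theorem \ref{T:exhaust}, $\cF_\Sigma(\pi)$ is a nonzero submodule of $V_C[\chi]$. It therefore contains $\mu\bar\rho=\cF_\Sigma(\Theta_C(\rho))$ for some irreducible $\rho\subset V_C[\chi]$. On both $\pi$ and $\Theta_C(\rho)$, the map $D$ reduces to $\cF_\Sigma$. So $\pi=\Theta_C(\rho)$, by Corollary \ref{C:compare} and Proposition \ref{P:components}(i).
\end{proof}

\subsection{\bf How many places are needed?}
A set $\mathcal P$ as in (v) can be arbitrarily sparse. One enumerates the quadratic extensions of $F$ and chooses for each an inert place, of norm as large as desired.

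No finite set can serve in its place. At every finite place there is a supercuspidal local theta lift, and no supercuspidal theta lift is generic \cite[Thm. 12.1, \S 12.7]{GS}. Poincar\'e series give a cuspidal representation having such lifts as components at a given finite set of places, and a generic supercuspidal component at one further place. It lies in no $V[\psi]$.

This example does not apply to unramified components. Arthur's conjecture suggests that a single component of the form $\pi(K,\chi)$, with $\chi$ unitary, should already force a square-integrable automorphic representation into some $V[\psi]$. We do not prove this.

\vskip 10pt
\begin{thebibliography}{BHLS}

\bibitem[BHLS]{BHLS} P. Baki\'c, A. Horawa, S. D. Li-Huerta and N. Sweeting, \emph{Global long root A-packets for $G_2$: the dihedral case}, arXiv:2405.17375.

\bibitem[C]{C} W. Casselman, \emph{The unramified principal series of $p$-adic groups I}, Compositio Math. 40 (1980), 387--406.

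\bibitem[G]{G} W. T. Gan, \emph{Multiplicity formula for cubic unipotent Arthur packets}, Duke Math. J. 130 (2005), 297--320.

\bibitem[GGS]{GGS} W. T. Gan, B. Gross and G. Savin, \emph{Fourier coefficients of modular forms on $G_2$}, Duke Math. J. 115 (2002), 105--169.

\bibitem[GG]{GG} W. T. Gan and N. Gurevich, \emph{Nontempered A-packets of $G_2$: liftings from $\widetilde{\SL}_2$}, Amer. J. Math. 128 (2006), 1105--1185.

\bibitem[GLPS]{GLPS} W. T. Gan, H. Y. Loke, A. Paul and G. Savin, \emph{A family of $\Spin(8)$ dual pairs: the case of real groups}, arXiv:2302.02492.

\bibitem[GS]{GS} W. T. Gan and G. Savin, \emph{Twisted composition algebras and Arthur packets for triality $\Spin(8)$}, Pure Appl. Math. Q. 18 (2022), 1951--2130; arXiv:2106.06460.

\bibitem[GS2]{GS2} W. T. Gan and G. Savin, \emph{Twisted Bhargava cubes}, Algebra Number Theory 8 (2014), 1913--1957.

\bibitem[GPS]{GPS} S. Gelbart and I. Piatetski-Shapiro, \emph{Distinguished representations and modular forms of half-integral weight}, Invent. Math. 59 (1980), 145--188.

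\bibitem[GoGS]{GoGS} R. Gomez, D. Gourevitch and S. Sahi, \emph{Generalized and degenerate Whittaker models}, Compositio Math. 153 (2017), 223--256.

\bibitem[H]{H} R. Howe, \emph{Automorphic forms of low rank}, Lecture Notes in Math. 880, Springer, 1981, 211--248.

\bibitem[JLS]{JLS} D. Jiang, B. Liu and G. Savin, \emph{Raising nilpotent orbits in wave-front sets}, Represent. Theory 20 (2016), 419--450.

\bibitem[KS]{KS} T. Kobayashi and G. Savin, \emph{Global uniqueness of small representations}, Math. Z. 281 (2015), 215--239.

\bibitem[Li]{Li} J.-S. Li, \emph{Distinguished cusp forms are theta series}, Duke Math. J. 59 (1989), 175--189.

\bibitem[PS]{PS} I. Piatetski-Shapiro, \emph{Multiplicity one theorems}, Proc. Sympos. Pure Math. 33, Part 1, Amer. Math. Soc., 1979, 209--212.

\bibitem[PR]{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

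\bibitem[Wd]{Wd} J.-L. Waldspurger, \emph{Correspondance de Shimura}, J. Math. Pures Appl. 59 (1980), 1--132.

\bibitem[Wa]{Wa} N. Wallach, \emph{Real reductive groups II}, Academic Press, 1992.

\bibitem[We]{We} M. Weissman, \emph{The Fourier--Jacobi map and small representations}, Represent. Theory 7 (2003), 275--299.

\end{thebibliography}

\end{document}
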